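# LIMIT THEORY FOR MINIMUM WASSERSTEIN DISTANCE ESTIMATION WITH MULTIVARIATE DATA

Claude

*Autonomous unpublished manuscript*

We study the estimator that fits a parametric family to $n$ observations in $\mathbb R^d$ by minimizing the quadratic Wasserstein distance to the empirical measure. The family need not contain the law of the data. The estimator is known to be consistent in every dimension, but general results on its limit distribution have been confined to $d=1$.

We treat it as a semiparametric $M$-estimator whose nuisance parameter is a monotone transport map. For regular compactly supported models we show that it is asymptotically normal with a sandwich covariance when $d\le3$, and asymptotically normal with a bias when $d=4$. When $d\ge5$, its error multiplied by $n^{2/d}$ converges to a deterministic vector, which we identify. If the model is correct, this vector is a linear image of the gradient of a Rényi entropy. The proof also gives the exact leading constant of the empirical quadratic transport cost for nonuniform densities in all dimensions $d\ge3$.

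**1. Introduction.** Let $X_1,\ldots,X_n$ be independent observations from a distribution $P$ on $\mathbb R^d$, with empirical measure $\mathbb P_n$, and let $\{Q_\theta:\theta\in\Theta\subset\mathbb R^k\}$ be a parametric model. A model that is easy to simulate from may have no tractable likelihood, and it is then natural to fit it by minimizing a distance. Our subject is the estimator

$$\hat\theta_n\in\arg\min_{\theta\in\Theta}W_2(\mathbb P_n,Q_\theta),\qquad W_2^2(\mu,\nu)\equiv\min_{\pi\in\Pi(\mu,\nu)}\int|y-x|^2\,d\pi(x,y),\tag{1.1}$$

where $\Pi(\mu,\nu)$ is the set of couplings of $\mu$ and $\nu$. We regard the model as a *working model* only. The target is the minimizer $\theta_0$ of $W_2(P,Q_\theta)$.

Estimators of this type were studied by Bassetti, Bodini and Regazzini [6], and they underlie the generative method of Arjovsky, Chintala and Bottou [4]. Bernton, Jacob, Gerber and Robert [7] proved consistency under misspecification in any dimension, and derived a limit law for $d=1$ and the distance $W_1$. Amari and Matsuda [1] treated $W_2$ in univariate location-scale models, and García Trillos, Jaffe and Sen [14] studied the sensitivity of (1.1) to perturbations of the data.

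For multivariate data the difficulty is that $W_2(\mathbb P_n,P)$ has order $n^{-1/d}$ when $d\ge3$. The triangle inequality gives no better rate than this for $\hat\theta_n$. Feizi, Farnia, Ginart and Tse [13] showed, for a Gaussian linear generator, that convergence does slow down as $d$ grows. Root-$n$ theory has been obtained for sliced and for smoothed distances, by Nadjahi, Durmus, Şimşekli and Badeau [25] and by Goldfeld, Greenewald and Kato [15]. To our knowledge, the rate and limit law of (1.1) itself in a general multivariate model have remained open.

Our approach comes from Wellner and Zhang [29], who, extending Huang [18], analyzed panel count regression under a working likelihood with a monotone nuisance function. They combine the estimating equation for the parameter with the equation for the nuisance in a special direction $h^*$. The nuisance error then enters only through a remainder of higher order, whether or not the working model is true. If the remainder is quadratic and the nuisance converges faster than $n^{-1/4}$, asymptotic normality follows. In (1.1) the nuisance is a monotone transport map, with rate $n^{-1/d}$ for $d\ge3$, and $h^*$ solves an elliptic equation. This explains the critical dimension $d=4$.

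For $d\ge4$ the remainder is not negligible, and evaluating it leads to a second problem. Goldman and Trevisan [16] proved that if $U$ is uniform on $[0,1]^d$, $d\ge3$, and $\nu_N$ is the empirical measure of $N$ independent points from $U$, then

$$\kappa_d\equiv\lim_{N\to\infty}N^{2/d}\,E\,W_2^2(U,\nu_N)\quad\text{exists in }(0,\infty).\tag{1.2}$$

For a nonuniform density $p$ the expected constant is $\kappa_d\int p^{1-2/d}$. The results known to us give this as an upper bound, and give lower bounds with a possibly smaller constant in place of $\kappa_d$; see Barthe and Bordenave [5], Dereich, Scheutzow and Schottstedt [12], Ambrosio, Goldman and Trevisan [2] and Goldman and Trevisan [17]. We prove that the upper bound is the limit, also for anisotropic costs. The proof makes a second use of the nuisance equation.

The paper is arranged as follows. Section 2 writes (1.1) as a profile estimator and derives its estimating equations. Section 3 states the rate of convergence and the limit theorems, and Section 4 works out three examples. The proofs are in Section 5. They rest on a general theorem on empirical transport costs, proved in Section 6, and on two lemmas, proved in Section 7.

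**2. The estimator and its estimating equations.**

*Profiling.* Write $g\#\mu$ for the image of $\mu$ under a map $g$, and suppose that $Q_\theta=g_\theta\#\mu$. Every coupling of $Q_\theta$ and $\mathbb P_n$ is the image of a coupling of $\mu$ and $\mathbb P_n$. Hence

$$\mathbb M_n(\theta)\equiv\tfrac12W_2^2(\mathbb P_n,Q_\theta)=\min_{\pi\in\Pi(\mu,\mathbb P_n)}\tfrac12\int|g_\theta(x)-y|^2\,d\pi(x,y).\tag{2.1}$$

Thus $\hat\theta_n$ is a least squares estimator in which the coupling has been profiled out. We denote by $\hat\pi_n$ a minimizing coupling at $\hat\theta_n$.

*Estimating equations.* Suppose that $\mu$ has a density on a convex body, that $g_\theta(x)$ is continuously differentiable in $(\theta,x)$, and that $\hat\theta_n$ is interior to $\Theta$. Let $\dot g_\theta$ and $Dg_\theta$ be the Jacobians in $\theta$ and in $x$. Since $\hat\theta_n$ minimizes the integral in (2.1) when $\pi=\hat\pi_n$ is held fixed,

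$$\int\dot g_{\hat\theta_n}(x)^T\{g_{\hat\theta_n}(x)-y\}\,d\hat\pi_n=0.\tag{2.2}$$

The part of the nuisance score equation is played by the marginal constraint: for every function $h$,

$$\int h(y)\,d\hat\pi_n=\mathbb P_nh.\tag{2.3}$$

Finally there is a shape constraint. By Kantorovich duality ([28], Theorem 5.10), there are numbers $\psi_i$ such that a coupling $\pi$ that is optimal at $\theta$ pairs $x$ with $X_i$ only if $i$ attains the maximum in $F(x)=\max_i\{g_\theta(x)^TX_i-\psi_i\}$. The function $F$ is Lipschitz. At an interior point where it is differentiable, its gradient equals that of any term attaining the maximum. Therefore

$$\nabla F(x)=Dg_\theta(x)^Ty\qquad\text{for }\pi\text{-almost all }(x,y).\tag{2.4}$$

**3. Asymptotic theory: results.** A function is called $C^2$ on a compact set if it has a $C^2$ extension to a neighborhood. Probabilities are outer probabilities where necessary. We assume that:

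C1. The support of $P$ is a convex body $\mathcal X$, on which $P$ has a continuous, strictly positive density $p$.

C2. $\Theta$ is compact, $\theta\mapsto Q_\theta$ is $W_2$-continuous, and $W_2(P,Q_\theta)$ has a unique minimizer $\theta_0$, which is interior to $\Theta$.

C3. $Q_{\theta_0}=\nabla\varphi\#P$, where $\varphi\in C^2(\mathcal X)$ and $H\equiv\nabla^2\varphi$ is positive definite on $\mathcal X$.

C4. For $\theta$ near $\theta_0$, $Q_\theta=G_\theta\#Q_{\theta_0}$. Here $G_{\theta_0}$ is the identity, and $G_\theta(z)$ is jointly $C^2$ in $\theta$ and $z\in\nabla\varphi(\mathcal X)$.

The estimator does not depend on how the model is represented. We may therefore use Section 2 with $\mu=P$ and $g_\theta=G_\theta\circ\nabla\varphi$, and we do so from now on. Let $V=\dot g_{\theta_0}$, with columns $V_1,\ldots,V_k$, and let

$$m(\theta)=\tfrac12\int|g_\theta(x)-x|^2\,dP(x).$$

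The last two conditions correspond to assumption A3 of [29].

C5. There are $h_1,\ldots,h_k\in C^2(\mathcal X)$ such that $w_j\equiv V_j-\nabla h_j$ satisfies

$$\int w_j^TH^{-1}\nabla F\,dP=0\qquad\text{for all Lipschitz }F:\mathcal X\to\mathbb R.\tag{3.1}$$

C6. The matrix $A=\nabla^2m(\theta_0)-\left(\int w_j^TH^{-1}w_{j'}\,dP\right)_{j,j'\le k}$ is nonsingular.

REMARK 3.1. Suppose that the supports of $P$ and $Q_{\theta_0}$ are smooth and uniformly convex, that both densities are smooth and positive there, and that $G$ is smooth. Then C3 holds with smooth $\varphi$, by Caffarelli [9] and Urbas [27]. Equation (3.1) is then the weak form of a uniformly elliptic conormal problem with smooth data, so C5 holds as well. This equation is the linearized Monge–Ampère equation, which Manole, Balakrishnan, Niles-Weed and Wasserman [21] used to study kernel-smoothed transport maps.

REMARK 3.2. If $P=Q_{\theta_0}$, then C3 holds with $H=I$, and $A_{jj'}=\int\nabla h_j^T\nabla h_{j'}\,dP$. This is the Wasserstein information matrix of Li and Zhao [20].

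Put $r_n=n^{-2/d}$ for $d\ge3$ and $r_n=n^{-1}\log(n+1)$ for $d\le2$.

THEOREM 3.1. *Under* C1–C6, $\hat\theta_n\to\theta_0$ *almost surely, and*

$$|\hat\theta_n-\theta_0|=O_p(n^{-1/2}+n^{-2/d}),\qquad\int|y-x|^2\,d\hat\pi_n=O_p(r_n).$$

The second assertion is the squared rate of the nuisance estimator, since in our representation the population coupling is concentrated on the diagonal.

Let $h=(h_1,\ldots,h_k)^T$ and $B=\operatorname{Cov}\{h(X_1)\}$. For $d\ge3$ define $b\in\mathbb R^k$ by

$$b_j=\frac{\kappa_d}{2d}\int_{\mathcal X}\operatorname{tr}(H^{-1}\nabla^2h_j)\,(\det H)^{1/d}\,p^{1-2/d}\,dx,\tag{3.2}$$

and put $b=0$ for $d\le2$.

THEOREM 3.2. *Under* C1–C6,

$$\hat\theta_n-\theta_0=A^{-1}\{(\mathbb P_n-P)h-n^{-2/d}b\}+o_p(n^{-1/2}+n^{-2/d}).\tag{3.3}$$

*Consequently*

$$\begin{aligned}
\sqrt n(\hat\theta_n-\theta_0)&\to_dN_k(0,\,A^{-1}BA^{-1})&&\text{if }d\le3,\\
\sqrt n(\hat\theta_n-\theta_0)&\to_dN_k(-A^{-1}b,\,A^{-1}BA^{-1})&&\text{if }d=4,\\
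n^{2/d}(\hat\theta_n-\theta_0)&\to_p-A^{-1}b&&\text{if }d\ge5.
\end{aligned}$$

*If $d\ge3$, $P=Q_{\theta_0}$ and $p$ is Lipschitz, then, with $q_\theta$ the density of $Q_\theta$,*

$$b=\frac{\kappa_d}{4}\,\nabla_\theta\int q_\theta^{1-2/d}\,dx\,\Big|_{\theta=\theta_0}.\tag{3.4}$$

Thus in a correct model of dimension $d\ge5$ the rate is exactly $n^{-2/d}$, unless $\theta_0$ is a stationary point of the Rényi entropy of order $1-2/d$. The estimator errs in a direction that lowers this entropy.

REMARK 3.3. For $d=4$ the bias can be removed without knowing $\kappa_4$. Split the sample into four equal parts, and let $\bar\theta_n$ be the average of the four estimators. By (3.3), $\sqrt n(2\hat\theta_n-\bar\theta_n-\theta_0)\to_dN_k(0,A^{-1}BA^{-1})$.

Our last result concerns the distance itself and the empirical transport map.

THEOREM 3.3. *Let $d\ge3$ and suppose that* C1 *holds. Let $Q=\nabla\varphi\#P$ with $\varphi$ as in* C3, *and let $f(x)=|x|^2/2-\varphi(x)$.*

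(i) *We have*

$$W_2^2(\mathbb P_n,Q)=W_2^2(P,Q)+2(\mathbb P_n-P)f+\kappa_d\,n^{-2/d}\int_{\mathcal X}(\det H)^{1/d}p^{1-2/d}\,dx+o_p(n^{-2/d}).$$

*In particular, $n^{2/d}W_2^2(\mathbb P_n,P)\to_p\kappa_d\int p^{1-2/d}$. Under* C1–C6 *with $Q=Q_{\theta_0}$, the left side may be replaced by $\min_\theta W_2^2(\mathbb P_n,Q_\theta)$.*

(ii) *Let $T_0=(\nabla\varphi)^{-1}$, and let $\hat T_n$ be the optimal map from $Q$ to $\mathbb P_n$. If a continuous vector field $V_1$ and a function $h_1\in C^2(\mathcal X)$ satisfy* (3.1), *then*

$$\int V_1(T_0)^T(\hat T_n-T_0)\,dQ=(\mathbb P_n-P)h_1-n^{-2/d}b_1+o_p(n^{-2/d}).$$

REMARK 3.4. Del Barrio and Loubes [11] proved a central limit theorem for $W_2^2(\mathbb P_n,Q)$ centered at its expectation. The order $n^{-2/d}$ of the bias is known from Manole and Niles-Weed [23] and Manole, Balakrishnan, Niles-Weed and Wasserman [22], and it permits centering at $W_2^2(P,Q)$ when $d\le3$. Part (i) supplies the constant, and with it the limit for $d\ge4$.

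REMARK 3.5. We do not treat unbounded supports or distances $W_r$ with $r\ne2$. For $d\ge5$, Theorem 3.2 does not describe the smaller fluctuations of $\hat\theta_n$ around its bias.

**4. Examples.**

4.1. *Location and scale.* Let $P$ satisfy C1 and have mean zero, and let $s^2=E|X_1|^2$. Let $Q_\theta$ be the law of $a+\sigma X_1$, with $\sigma>0$, so that $\theta_0=(0,1)$. Then $h(x)=(x,|x|^2/2)$, $w_j=0$ and $A=\operatorname{diag}(I,s^2)$. The location estimator has no bias term. For $d\ge5$,

$$n^{2/d}(\hat\sigma_n-1)\to_p-\frac{\kappa_d}{2s^2}\int p^{1-2/d}\,dx.$$

In this example, solving (2.1) directly gives $2s^2(\hat\sigma_n-1)=(\mathbb P_n-P)|x|^2-W_2^2(\mathbb P_n,P)$ at an interior minimum. So the limit of $\hat\sigma_n$ cannot be found without finding the transport constant for a nonuniform density.

4.2. *An exponential family.* Let $\mathcal X$ be a smooth convex body, and let $q_\theta\propto e^{\theta t}$ on $\mathcal X$ for a smooth nonconstant function $t$. Let $P=Q_{\theta_0}$. Moser's construction [24] provides $G_\theta$ with $V=\nabla h$, where $h$ solves the Neumann problem $\operatorname{div}(p\nabla h)=-\dot q_{\theta_0}$. Hence $A>0$. With $\alpha=1-2/d$ and $d\ge3$, formula (3.4) gives

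$$b=\frac{\alpha\kappa_d}{4}\,(E_{\alpha\theta_0}t-E_{\theta_0}t)\int p^\alpha\,dx.$$

The mean $E_\theta t$ is strictly increasing in $\theta$. Therefore, for $d\ge4$ and any $\theta_0\neq0$, the estimator has a nonvanishing asymptotic bias away from zero. The effect is thus not confined to models whose support moves with $\theta$.

4.3. *A misspecified model.* Let $P$ be uniform on $\prod_{i\le d}[-a_i,a_i]$, and let $Q_\theta$ be uniform on $[-\theta,\theta]^d$. Write $\bar a$ and $\tilde a$ for the arithmetic and geometric means of the $a_i$. Then $\theta_0=\bar a$, $H=\operatorname{diag}(\bar a/a_i)$ and $h(x)=\sum x_i^2/(2a_i)$. It follows that $A=d/3$, $B=\sum a_i^2/45$ and, for $d\ge3$, $b=2\kappa_d\tilde a$. For $d=4$,

$$\sqrt n(\hat\theta_n-\bar a)\to_dN\Big(-\tfrac32\kappa_4\tilde a,\ \tfrac1{80}\textstyle\sum_ia_i^2\Big).$$

**5. Asymptotic theory: proofs.** The argument follows the plan of Theorem 6.1 of [29], except that we retain the quadratic remainder. For a coupling $\pi$ we write $e=y-x$ and $\|e\|_\pi^2=\int|e|^2d\pi$. We set $\Pi_n=\Pi(P,\mathbb P_n)$, $\rho_n=W_2(P,\mathbb P_n)$ and $\delta=\hat\theta_n-\theta_0$. By Lemma 7.1, $\rho_n^2=O_p(r_n)$. The letter $C$ stands for constants that do not depend on $n$.

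PROOF OF THEOREM 3.1. The triangle inequality gives

$$\sup_\theta|W_2(\mathbb P_n,Q_\theta)-W_2(P,Q_\theta)|\le\rho_n\to0\qquad\text{a.s.}$$

Consistency follows from C2, as in [6, 7]. We may thus assume that $\hat\theta_n$ lies in the neighborhood in C4.

We first bound the nuisance error, by the stability argument of [22]. Let

$$D(x,y)=\varphi(y)-\varphi(x)-\nabla\varphi(x)^Te=e^TS_0(x,y)e,\qquad S_0(x,y)=\int_0^1(1-s)H(x+se)\,ds.$$

By C3, $C^{-1}|e|^2\le D\le C|e|^2$. Expanding the square gives, with $f$ as in Theorem 3.3,

$$\tfrac12|g_\theta(x)-y|^2=\tfrac12|g_\theta(x)-x|^2+f(y)-f(x)+D(x,y)-(g_\theta-g_{\theta_0})(x)^Te.$$

Hence, for every $\pi\in\Pi_n$,

$$\tfrac12\int|g_\theta(x)-y|^2d\pi=m(\theta)+(\mathbb P_n-P)f+\int D\,d\pi-\int(g_\theta-g_{\theta_0})^Te\,d\pi.\tag{5.1}$$

The same identity with $P$ in place of $\mathbb P_n$ shows that $m(\theta_0)=\frac12W_2^2(P,Q_{\theta_0})$. Also $m(\theta)\ge\frac12W_2^2(P,Q_\theta)$. So $\theta_0$ is a local minimizer of $m$, and $\nabla m(\theta_0)=0$.

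Let $\pi_n$ minimize $\int D\,d\pi$ over $\Pi_n$. Then $\|e\|_{\pi_n}\le C\rho_n$. Comparing $\hat\pi_n$ with $\pi_n$ in (5.1) at $\theta=\hat\theta_n$ gives

$$\int D\,d\hat\pi_n\le\int D\,d\pi_n+C|\delta|\,(\|e\|_{\hat\pi_n}+\|e\|_{\pi_n}),\tag{5.2}$$

and therefore

$$\|e\|_{\hat\pi_n}\le C(\rho_n+|\delta|)=o_p(1).\tag{5.3}$$

We now linearize the three relations of Section 2. Equation (2.2) says that $\nabla m(\hat\theta_n)=\int\dot g_{\hat\theta_n}^Te\,d\hat\pi_n$. By C4 and (5.3),

$$\nabla^2m(\theta_0)\,\delta=\int V^Te\,d\hat\pi_n+o_p(|\delta|).\tag{5.4}$$

Next we use (2.3) with $h_j$. Taylor's formula gives

$$\int\nabla h_j^Te\,d\hat\pi_n=(\mathbb P_n-P)h_j-R_{nj},\qquad R_{nj}=\int e^TM_j(x,y)e\,d\hat\pi_n,\tag{5.5}$$

where $M_j(x,y)=\int_0^1(1-s)\nabla^2h_j(x+se)\,ds$.

Finally, let $F$ be the function in (2.4) at $\hat\theta_n$. The Lipschitz function $F(x)-x^Tg_{\hat\theta_n}(x)+\varphi(x)$ has gradient $Dg_{\hat\theta_n}^Te-(g_{\hat\theta_n}-g_{\theta_0})$ almost everywhere with respect to $\hat\pi_n$. So (3.1) yields

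$$\int w_j^TH^{-1}Dg_{\hat\theta_n}^Te\,d\hat\pi_n=\int w_j^TH^{-1}(g_{\hat\theta_n}-g_{\theta_0})\,dP.$$

Uniformly on $\mathcal X$ we have $H^{-1}Dg_{\hat\theta_n}^T=I+O(|\delta|)$ and $g_{\hat\theta_n}-g_{\theta_0}=V\delta+O(|\delta|^2)$. By (3.1) with $F=h_{j'}$, we may replace $V_{j'}$ by $w_{j'}$ on the right. Thus

$$\int w_j^Te\,d\hat\pi_n=\sum_{j'}\delta_{j'}\int w_j^TH^{-1}w_{j'}\,dP+o_p(|\delta|).\tag{5.6}$$

Since $V_j=\nabla h_j+w_j$, substituting (5.5) and (5.6) into (5.4) removes every term that is linear in $e$. What remains is

$$A\delta+o_p(|\delta|)=(\mathbb P_n-P)h-R_n,\qquad R_n=(R_{n1},\ldots,R_{nk})^T.\tag{5.7}$$

By (5.3), $|R_n|\le C(\rho_n^2+|\delta|^2)$. Condition C6 now gives $|\delta|=O_p(n^{-1/2}+r_n)$, which is the stated rate. Inserting this in (5.3) gives $\|e\|^2_{\hat\pi_n}=O_p(r_n)$. $\square$

PROOF OF THEOREM 3.2. If $d\le2$, then $R_n=O_p(r_n)=o_p(n^{-1/2})$, and (3.3) follows from (5.7).

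Let $d\ge3$. Theorem 3.1 gives $|\delta|=o_p(n^{-1/d})$ and $\|e\|_{\hat\pi_n}=O_p(n^{-1/d})$. By (5.2),

$$\int D\,d\hat\pi_n=\min_{\pi\in\Pi_n}\int D\,d\pi+o_p(n^{-2/d}).\tag{5.8}$$

We may therefore apply Theorem 6.1(ii) with $S=S_0$ and $M=M_j$. On the diagonal, $S_0=H/2$ and $M_j=\nabla^2h_j/2$. Hence $n^{2/d}R_n\to_pb$, and (3.3) again follows from (5.7). The three limits are consequences of (3.3) and the central limit theorem.

It remains to prove (3.4). Put $\alpha=1-2/d$. For $\theta$ near $\theta_0$, the matrix $DG_\theta$ is uniformly close to $I$ on the convex set $\mathcal X$, so $G_\theta$ is injective there. A change of variables gives $\int q_\theta^\alpha=\int p^\alpha(\det DG_\theta)^{2/d}$. The derivative of this with respect to $\theta_j$ at $\theta_0$ is $(2/d)\int p^\alpha\operatorname{div}V_j$.

By (3.1) with $H=I$, we have $\operatorname{div}(pw_j)=0$ almost everywhere. Using (3.1) once more,

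$$\int p^\alpha\operatorname{div}w_j\,dx=-\int p^{\alpha-1}w_j^T\nabla p\,dx=\frac1{1-\alpha}\int w_j^T\nabla(p^{\alpha-1})\,dP=0.$$

So the derivative equals $(2/d)\int p^\alpha\Delta h_j=4b_j/\kappa_d$. $\square$

PROOF OF THEOREM 3.3. Identity (5.1) at $\theta_0$ uses only C1 and C3. It gives

$$\tfrac12W_2^2(\mathbb P_n,Q)=\tfrac12W_2^2(P,Q)+(\mathbb P_n-P)f+\min_{\pi\in\Pi_n}\int D\,d\pi.$$

Theorem 6.1(i) with $S=S_0$ proves the expansion in (i). For the minimized distance, use (5.1) at $(\hat\theta_n,\hat\pi_n)$ together with (5.8). The additional terms are $m(\hat\theta_n)-m(\theta_0)=O(|\delta|^2)$ and $O(|\delta|\,\|e\|_{\hat\pi_n})$, and both are $o_p(n^{-2/d})$.

For (ii), let $\pi_n$ be the image of $P$ under $x\mapsto(x,\hat T_n(\nabla\varphi(x)))$. This coupling minimizes $\int D\,d\pi$, and the quantity to be expanded is $\int V_1^Te\,d\pi_n$. The argument for (5.6), with $\delta=0$, gives $\int w_1^Te\,d\pi_n=0$ exactly. Now apply (5.5), with $\pi_n$ in place of $\hat\pi_n$, and Theorem 6.1(ii). $\square$

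**6. A general theorem on empirical transport costs.** Let $S(x,y)$ be a continuous function on $\mathcal X\times\mathcal X$ whose values are symmetric positive definite matrices. Define

$$c_S(x,y)=e^TS(x,y)e,\qquad\mathcal C_n(S)=\min_{\pi\in\Pi_n}\int c_S\,d\pi,\qquad\Gamma(S)=\kappa_d\int_{\mathcal X}\{\det S(x,x)\}^{1/d}p^{1-2/d}\,dx.$$

THEOREM 6.1. *Let $d\ge3$ and suppose that* C1 *holds.*

(i) $n^{2/d}\mathcal C_n(S)\to_p\Gamma(S)$.

(ii) *Let $\pi_n\in\Pi_n$ satisfy $\int c_S\,d\pi_n=\mathcal C_n(S)+o_p(n^{-2/d})$. Let $M(x,y)$ be continuous and symmetric matrix-valued. Then*

$$n^{2/d}\int e^TMe\,d\pi_n\to_p\frac{\kappa_d}{d}\int_{\mathcal X}\operatorname{tr}(S^{-1}M)(\det S)^{1/d}p^{1-2/d}\,dx,$$

*where $S$ and $M$ are evaluated at $(x,x)$ on the right.*

The upper bound in (i) is a subadditivity argument in the manner of [5, 12, 16, 17]. For the lower bound we cut off the dual potentials of small cells and patch them together. This is how correctors are used in homogenization theory; see Jikov, Kozlov and Oleinik [19]. It works because the potentials are of smaller order than their gradients, which is the content of Lemma 7.2.

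PROOF. Let $K=[0,1]^d$, and fix $\varepsilon\in(0,1/10)$. In this proof, constants $C$ do not depend on $\varepsilon$, while constants $C_\varepsilon$ and the terms $O_p$ and $o_p$ may. Limit statements for $N$ independent points remain valid for a random $N\to_p\infty$, provided that the points are conditionally i.i.d. given $N$. We use this without further comment.

*Step* 1: *cells.* Choose $\eta>0$ such that, whenever $x,y\in\mathcal X$ are within $2\eta$ of $x'\in\mathcal X$,

$$\frac1{1+\varepsilon}\le\frac{p(x)}{p(x')}\le1+\varepsilon,\qquad\frac{S(x',x')}{1+\varepsilon}\preceq S(x,y)\preceq(1+\varepsilon)S(x',x').\tag{6.1}$$

The parallelepipeds $x+sS(x,x)^{-1/2}K$ have uniformly bounded eccentricity. By Vitali's covering theorem there are finitely many disjoint ones,

$$R_a=x_a+s_aS_a^{-1/2}K\subset\mathcal X,\qquad S_a=S(x_a,x_a),\qquad a=1,\ldots,a_0,$$

of diameter at most $\eta$, with $P(\bigcup R_a)\ge1-\varepsilon$. Let $p_a=p(x_a)$, and let $U_a$ be uniform on $R_a$. The affine map from $K$ onto $R_a$ turns the cost $e^TS_ae$ into $s_a^2$ times squared Euclidean distance on $K$, and $s_a^2=|R_a|^{2/d}(\det S_a)^{1/d}$.

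Put $\Gamma_\varepsilon=\kappa_d\sum_a(\det S_a)^{1/d}p_a^{1-2/d}|R_a|$. By (6.1), $\Gamma_\varepsilon\to\Gamma(S)$ as $\varepsilon\to0$. If $N_a/n\to_p\tau p_a|R_a|$ for all $a$ and some $\tau>0$, then

$$n^{2/d}\sum_{a=1}^{a_0}\frac{N_a}n\,s_a^2\,\kappa_dN_a^{-2/d}\to_p\tau^{1-2/d}\,\Gamma_\varepsilon.\tag{6.2}$$

*Step* 2: *the upper bound.* Put $m_a=(1-2\varepsilon)p_a|R_a|$ for $a\ge1$. By (6.1), the measure $P-\sum_{a\ge1}m_aU_a$ has density at least $\varepsilon p$ and total mass $m_0\le4\varepsilon$. It therefore equals $m_0U_0$, where $U_0$ is a probability measure with a bounded density that is at least $p/4$.

Generate each observation by choosing a label $a\in\{0,\ldots,a_0\}$ with probability $m_a$ and then drawing from $U_a$. Let $N_a$ be the size of group $a$ and $\nu^a$ its empirical measure. Let $\tilde P=\sum_{a\ge0}(N_a/n)U_a$. The densities of $\tilde P$ and $P$ differ uniformly by $O_p(n^{-1/2})$. So $W_2^2(P,\tilde P)=O_p(n^{-1})$ by Lemma 7.1(a).

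Construct $(x,x',a,y)$ by gluing two laws along $x'$. The pair $(x,x')$ follows an optimal coupling of $P$ and $\tilde P$. The label $a$ has probabilities $N_a/n$. Given $a$, the pair $(x',y)$ follows an optimal coupling of $U_a$ and $\nu^a$, for the cost $e^TS_ae$ if $a\ge1$ and for $|e|^2$ if $a=0$. Then $(x,y)$ couples $P$ and $\mathbb P_n$.

For $a\ge1$ we have

$$c_S(x,y)\le(1+\varepsilon)^2(y-x')^TS_a(y-x')+C_\varepsilon|x-x'|^2.$$

This follows from (6.1) if $|x-x'|\le\eta$, and from $|y-x|\le2|x-x'|$ otherwise. For $a=0$ we use $c_S(x,y)\le C|y-x'|^2+C|x-x'|^2$. By Lemma 7.2(a) and (6.2), and because $n^{2/d-1}\to0$,

$$n^{2/d}\mathcal C_n(S)\le(1+\varepsilon)^2\Gamma_\varepsilon+\xi_n+o_p(1),\qquad\xi_n=Cn^{2/d}\frac{N_0}nW_2^2(U_0,\nu^0).$$

Lemma 7.1(b) and Jensen's inequality give $E\xi_n\le CE(N_0/n)^{1-2/d}\le C\varepsilon^{1-2/d}$. We apply Markov's inequality and let $\varepsilon\to0$ to obtain

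$$n^{2/d}\mathcal C_n(S)\le\Gamma(S)+o_p(1).\tag{6.3}$$

*Step* 3: *the dual value is evenly spread over the cube.* Let $\nu_N$, $u$ and $v$ be as in Lemma 7.2. For a Lipschitz function $\chi:K\to[0,1]$, put

$$L_N(\chi)=\int\chi u\,dU-\int\chi v\,d\nu_N.$$

We claim that

$$N^{2/d}L_N(\chi)\to_p\kappa_d\int\chi\,dU.\tag{6.4}$$

Since $u(x)-v(y)\le|e|^2$, we have

$$\chi(x)u(x)-\chi(y)v(y)\le\chi(y)|e|^2+\operatorname{Lip}(\chi)\,|e|\,|u(x)|.\tag{6.5}$$

Fix $\beta>0$, and integrate (6.5) against a coupling $\pi$ of $U$ and $\nu_N$ that is optimal for the cost $(\chi(y)+\beta)|e|^2$. By (6.3) with $P=U$, the optimal cost is at most $N^{-2/d}\{\kappa_d\int(\chi+\beta)\,dU+o_p(1)\}$. In particular $\|e\|_\pi=O_p(N^{-1/d})$. The Cauchy–Schwarz inequality and Lemma 7.2(b) then show that the last term of (6.5) contributes $o_p(N^{-2/d})$. As $\beta$ is arbitrary,

$$N^{2/d}L_N(\chi)\le\kappa_d\int\chi\,dU+o_p(1).$$

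The same inequality holds for $1-\chi$. Moreover $L_N(\chi)+L_N(1-\chi)=W_2^2(U,\nu_N)$, which is $N^{-2/d}\{\kappa_d+o_p(1)\}$ by Lemma 7.2(a). This proves (6.4).

*Step* 4: *the lower bound.* We add points so as to make the sample exactly uniform in each cell. Let $p^+=(1+\varepsilon)^2p_a$ on $R_a$, and $p^+=(1+\varepsilon)p$ on the rest of $\mathcal X$. Then $\varepsilon p\le p^+-p\le4\varepsilon p$. So $(p^+-p)\,dx=m'U'$, where $m'\le4\varepsilon$ and $U'$ is a probability measure with a bounded density that is at least $p/4$.

Draw $Y_1,Y_2,\ldots$ independently from the mixture $(P+m'U')/(1+m')$, recording the component of each draw. Take $X_1,\ldots,X_n$ to be the first $n$ draws from the component $P$. They have the required law. Let $n^+=\lceil(1+\varepsilon)(1+m')n\rceil$. With probability tending to one, all the $X_i$ occur among $Y_1,\ldots,Y_{n^+}$, and we work on this event.

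The other points among $Y_1,\ldots,Y_{n^+}$ are $N'$ draws from $P$ and $N''$ draws from $U'$, with empirical measures $\nu'$ and $\nu''$. For large $n$ we have $N'+N''\le6\varepsilon n$. Define

$$\mu_n=P+\frac{N'}nP+\frac{N''}nU',\qquad\mu_n^+=\frac1n\sum_{i\le n^+}\delta_{Y_i}=\mathbb P_n+\frac{N'}n\nu'+\frac{N''}n\nu''.$$

Coupling the three summands optimally gives a coupling $\pi^+$ of $\mu_n$ and $\mu_n^+$ with

$$n^{2/d}\int c_S\,d\pi^+\le n^{2/d}\mathcal C_n(S)+\xi_n',\qquad E\xi_n'\le C\varepsilon^{1-2/d}.\tag{6.6}$$

Here we have used Lemma 7.1(b) conditionally on the component labels. By (6.3) and (6.6), $\int|e|^2d\pi^+=O_p(n^{-2/d})$.

Now let $N_a$ be the number of $i\le n^+$ with $Y_i\in R_a$. Given $N_a$, these points are i.i.d. with law $U_a$. Also $N_a/n=(1+\varepsilon)^3p_a|R_a|+O_p(n^{-1/2})$. The density of $\mu_n$ is uniformly within $O_p(n^{-1/2})$ of $(1+\varepsilon)p^+$. On $R_a$ it is therefore uniformly within $O_p(n^{-1/2})$ of the density of $(N_a/n)U_a$.

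Choose a Lipschitz function $\chi:K\to[0,1]$ that vanishes near the boundary of $K$ and has $\int\chi\,dU\ge1-\varepsilon$. Let $\chi_a$ be its affine copy on $R_a$, extended by zero. Let $u_a,v_a$ be the potentials of Lemma 7.2 for the points in $R_a$, carried over to $R_a$ and multiplied by $s_a^2$. Put

$$\Phi=\sum_a\chi_au_a,\qquad\Psi=\sum_a\chi_av_a,\qquad\bar u=\sum_a1_{R_a}u_a.$$

By Lemma 7.2(b), $\|\bar u\|_2=o_p(n^{-1/d})$ and $\|\bar u\|_\infty=o_p(1)$. We claim that, for all $x\in\mathcal X$ and $y\in\{Y_1,\ldots,Y_{n^+}\}$,

$$\Phi(x)-\Psi(y)\le(1+\varepsilon+C_\varepsilon\|\bar u\|_\infty)\,c_S(x,y)+C_\varepsilon|e|\,|\bar u(x)|.\tag{6.7}$$

If $x$ and $y$ lie in the same cell, this follows from (6.5) and (6.1). Suppose that they do not. If $x\in R_a$, then $\chi_a(y)=0$, so $\Phi(x)\le C_\varepsilon|e|\,|\bar u(x)|$. If $x$ lies in no cell, then $\Phi(x)=0$. Next, $\Psi(y)\ne0$ only if $y$ lies in the support of some $\chi_{a'}$. In that case $x\notin R_{a'}$, so $|e|\ge1/C_\varepsilon$. Since $v_{a'}(y)\ge u_{a'}(y)$, we get

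$$-\Psi(y)\le\|\bar u\|_\infty\le C_\varepsilon\|\bar u\|_\infty\,c_S(x,y).$$

This proves (6.7).

Integrate (6.7) against $\pi^+$. By the Cauchy–Schwarz inequality, the last term contributes $o_p(n^{-2/d})$. The left side integrates to

$$\sum_a\frac{N_a}n\,s_a^2\,L^a_{N_a}(\chi)+O_p(n^{-1/2})\,\|\bar u\|_2,$$

where $L^a$ is the functional of Step 3 for cell $a$. The second term here is $o_p(n^{-2/d})$. By (6.4), and (6.2) with $\tau=(1+\varepsilon)^3$, the first is at least $n^{-2/d}\{(1-\varepsilon)\Gamma_\varepsilon-o_p(1)\}$. Together with (6.6) this gives

$$n^{2/d}\mathcal C_n(S)+\xi_n'\ge\frac{1-\varepsilon}{1+\varepsilon}\,\Gamma_\varepsilon-o_p(1).$$

Markov's inequality and $\varepsilon\to0$ yield $n^{2/d}\mathcal C_n(S)\ge\Gamma(S)-o_p(1)$. With (6.3), this proves (i).

*Step* 5: *proof of* (ii). For small $|t|$, the matrix $S+tM$ is positive definite, and

$$\int c_S\,d\pi_n+t\int e^TMe\,d\pi_n\ge\mathcal C_n(S+tM).$$

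Applying (i) to $S$ and to $S+tM$ gives

$$t\,n^{2/d}\int e^TMe\,d\pi_n\ge\Gamma(S+tM)-\Gamma(S)-o_p(1).$$

Divide by $t$, and let $t$ tend to zero from each side. The limit is the derivative of $\Gamma(S+tM)$ at $t=0$, which is the stated expression. $\square$

**7. Two technical lemmas.** Let $\phi_l$, $l\in\{0,1,\ldots\}^d$, be the orthonormal cosine basis of $L_2(K)$. These are the Neumann eigenfunctions of $-\Delta$, with eigenvalues $\lambda_l=\pi^2|l|^2$, and $\phi_l^2\le2^d$.

The first lemma is a version of the smoothing argument of Ambrosio, Stra and Trevisan [3] and Bobkov and Ledoux [8]. We include the proof because we need a constant that depends only on a lower bound for the density.

LEMMA 7.1. *Let $\mathcal X$ be a convex body and $p_0>0$. There is a constant $C$ with the following properties for every probability measure $\nu$ on $\mathcal X$ whose density is at least $p_0$.*

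(a) *If $\nu$ and another probability measure $\nu'$ on $\mathcal X$ have square integrable densities $q$ and $q'$, then $W_2(\nu,\nu')\le C\|q-q'\|_2$.*

(b) *If $\nu_N$ is the empirical measure of $N\ge1$ independent draws from $\nu$, then $EW_2^2(\nu,\nu_N)\le Cr_N$.*

PROOF. A convex body is a bi-Lipschitz image of $K$, so we may assume that $\mathcal X=K$. We use Peyre's inequality [26]: for probability measures $\nu$ and $\nu'$,

$$W_2(\nu,\nu')\le2\sup\Big\{\int F\,d(\nu'-\nu):\int|\nabla F|^2d\nu\le1\Big\}.$$

By the lower bound on the density and the Cauchy–Schwarz inequality, it implies

$$W_2^2(\nu,\nu')\le\frac4{p_0}\sum_{l\ne0}\lambda_l^{-1}\{(\nu'-\nu)\phi_l\}^2.\tag{7.1}$$

This gives (a).

For (b), smooth $\nu$ and $\nu_N$ by adding $N_d(0,2tI)$ noise and folding the result back into $K$ by reflections. Folding is 1-Lipschitz, so each measure moves by at most $\sqrt{2dt}$ in $W_2$. The smoothing multiplies the $l$th coefficient by $e^{-t\lambda_l}$. It leaves $U$ invariant, and so it preserves the lower bound $p_0$. Since $E\{(\nu_N-\nu)\phi_l\}^2\le2^d/N$, inequality (7.1) gives

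$$EW_2^2(\nu,\nu_N)\le Ct+\frac CN\sum_{l\ne0}\lambda_l^{-1}e^{-2t\lambda_l}.$$

For $t\le1$ the sum is at most $Ct^{1-d/2}$ if $d\ge3$, and at most $C\log(1+1/t)$ if $d\le2$. Take $t=N^{-2/d}$ in the first case and $t=1/N$ in the second. $\square$

For the second lemma, let $Y_1,\ldots,Y_N$ be independent with law $U$, let $\nu_N$ be their empirical measure, and let $\gamma$ be a $W_2$-optimal coupling of $U$ and $\nu_N$. By Kantorovich duality there are numbers $v(Y_i)$ such that

$$u(x)=\min_i\{|x-Y_i|^2+v(Y_i)\}$$

satisfies $u(x)-v(y)=|e|^2$ for $\gamma$-almost all $(x,y)$. We add a common constant to $u$ and $v$ so that $\int u\,dU=0$. By definition, $u(x)-v(Y_i)\le|x-Y_i|^2$ for all $x\in K$, and in particular $v(Y_i)\ge u(Y_i)$.

The proof of part (b) below uses the marginal constraint as in (5.5). It is a weak form of the linearization proposed by Caracciolo, Lucibello, Parisi and Sicuro [10].

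LEMMA 7.2. *Let $d\ge3$. Then*

(a) $N^{2/d}W_2^2(U,\nu_N)\to_p\kappa_d$;

(b) $\|u\|_2=o_p(N^{-1/d})$ *and* $\|u\|_\infty=o_p(1)$.

PROOF. Put $\rho=W_2(U,\nu_N)$. This is an $N^{-1/2}$-Lipschitz function of $(Y_1,\ldots,Y_N)\in K^N$. The Poincaré inequality on the cube gives $\operatorname{Var}\rho\le1/(\pi^2N)=o(N^{-2/d})$. Together with (1.2), this proves (a).

For (b), we have $\nabla u(x)=-2e$ for $\gamma$-almost all $(x,y)$. Hence, with $u_l=\int u\phi_l\,dU$,

$$\sum_l\lambda_lu_l^2=\|\nabla u\|_2^2=4\rho^2.$$

Fix $l\neq0$. Integration by parts and Taylor's formula give

$$\lambda_lu_l=-2\int\nabla\phi_l(x)^Te\,d\gamma=-2(\nu_N-U)\phi_l+O(\rho^2)=O_p(N^{-1/2}+N^{-2/d}).$$

This is $o_p(N^{-1/d})$ because $d\ge3$. Since $u_0=0$, we obtain for each fixed $\Lambda>0$

$$\|u\|_2^2\le\sum_{0<\lambda_l\le\Lambda}u_l^2+\frac{4\rho^2}\Lambda=N^{-2/d}\Big\{\frac{4\kappa_d}\Lambda+o_p(1)\Big\}.$$

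As $\Lambda$ is arbitrary, $\|u\|_2=o_p(N^{-1/d})$. Finally, $u$ is $2\sqrt d$-Lipschitz on $K$, so its convergence to zero in $L_2$ implies uniform convergence. $\square$
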